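\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\dv}{\operatorname{div}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title[Gehring's conjecture for the linear dilatation]{Gehring's conjecture for the linear dilatation and sharp dimension distortion in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a quasiregular mapping in $\R^3$ with linear dilatation at most $K$ belongs to $W^{1,p}_{\rm loc}$ for every $p<3K/(K-1)$. This gives the optimal bounds for both compression and expansion of Hausdorff dimension, the exact analogue in space of Astala's theorem. The results follow from a sharp integral inequality for mappings of finite distortion, which we obtain by proving that a new integrand of Burkholder type is quasiconvex.
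\end{abstract}

\maketitle

\section{Introduction}
Let $f$ be a quasiconformal, or just quasiregular, mapping in $\R^n$. Its linear dilatation $H_f(x)$ is the ratio of the largest and smallest singular values of $Df(x)$, that is, the eccentricity of the image of an infinitesimal ball. A conjecture going back to Gehring \cite{G1,G2}, see also Iwaniec and Martin \cite[Conjecture 0.9]{IM}, says that
\begin{equation}\label{conj}
H_f\le K \ \text{ a.e.}\quad\Longrightarrow\quad f\in W^{1,p}_{\rm loc}\ \text{ for all } p<\frac{nK}{K-1}.
\end{equation}
The question is closely tied to distortion of dimension. As Hitruhin \cite{H} points out in his study of exponentially integrable distortion, pointwise stretching bounds are accurate only for very small sets. For larger sets one has to know how often a given rate of stretching can occur, and \eqref{conj} is the expected answer when the distortion is bounded.

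In the plane \eqref{conj} was proved by Astala \cite{A}. Recently Agazzi et al.\ \cite{Ag} showed by a real variable argument that the planar Burkholder integrand is quasiconvex. Building on this, Huang, Bian and Li \cite{HBL} obtained in all dimensions the exponent in \eqref{conj}, together with a weak endpoint estimate, under the stronger assumption that the outer dilatation $K_O=\|Df\|^n/J_f$ is at most $K$. In $\R^3$ we have $H_f\le K_O\le H_f^2$, and both equalities occur. So for the linear dilatation their theorem gives the exponent $3K^2/(K^2-1)$. We prove the conjectured exponent.

\begin{theorem}\label{T1}
Let $K>1$ and let $f:\Omega\to\R^3$, $\Omega\subset\R^3$, be quasiregular with $H_f\le K$ almost everywhere. Then $f\in W^{1,p}_{\rm loc}(\Omega)$ for every $p<3K/(K-1)$. This fails in general for $p=3K/(K-1)$.
\end{theorem}

Unlike the outer dilatation, the linear dilatation is the same for a mapping and its inverse. Hence we get the sharp bounds for compression and expansion at the same time.

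\begin{theorem}\label{T2}
Let $f$ be a quasiconformal mapping of $\Omega\subset\R^3$ with $H_f\le K$ almost everywhere, and let $E\subset\Omega$ have Hausdorff dimension $\dim E\in(0,3)$. Then
\begin{equation}\label{dim}
\frac1K\Big(\frac1{\dim E}-\frac13\Big)\le\frac1{\dim f(E)}-\frac13\le K\Big(\frac1{\dim E}-\frac13\Big).
\end{equation}
Each bound is attained, for every $K$ and every value of $\dim E$.
\end{theorem}

The method also applies when the distortion is unbounded. The next result is a spatial counterpart of the weighted inequality of Astala, Iwaniec, Prause and Saksman \cite{AIPS}.

\begin{theorem}\label{T3}
Let $p>3$, let $\Omega\subset\R^3$ be bounded and let $f\in \mathrm{id}+W^{1,p}_0(\Omega,\R^3)$ have finite distortion. Then
\begin{equation}\label{weighted}
\int_\Omega\Big(\frac{p}{H_f}-p+3\Big)(H_fJ_f)^{p/3}\le 3|\Omega|.
\end{equation}
Equality holds for $|x|^{1/K-1}x$ in the unit ball whenever $p<3K/(K-1)$.
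\end{theorem}

All three theorems come from one integrand. For $p>3$ and a matrix $A\in\R^{3\times3}$ with singular values $\lambda_1,\lambda_2,\lambda_3$ put
\[
\J(A)=\frac{(p-3)^2|\det A|+(2p-5)\det A}{(p-2)^2},
\]
so that $\J(A)=\det A$ when $\det A\ge0$. Let $\tau=\tau(A)$ be the largest of the three real roots of
\begin{equation}\label{cubic}
\tau^3-(\lambda_1\lambda_2+\lambda_2\lambda_3+\lambda_3\lambda_1)\,\tau+2\J(A)=0 .
\end{equation}

\begin{theorem}\label{T4}
For every $p>3$ the function $\B_p(A)=(p-3)\tau^p-p\,\tau^{p-3}\J(A)$ is quasiconvex on $\R^{3\times3}$.
\end{theorem}

The proofs in \cite{Ag,HBL} project a gradient, or its minors, onto a convex constraint. Our approach is different. We exhibit a vector field, built from the polar decomposition of the differential, whose divergence is positive at non-affine solutions of the Euler--Lagrange equations of a regularized $\B_p$. This yields a $W^{2,2}$ estimate, which lets us construct a gradient flow that carries any periodic perturbation towards the affine map. Correcting a quadratic expression in second derivatives by an exact form is a device also used, for a planar energy, by Bruno and Pasqualotto \cite{BP}.

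Finally, let us say what is not proved here. We do not treat $n\ge4$, or the weak estimate at the endpoint. There is also a stronger form of the conjecture, in which $K$ is replaced by $K_*^{1/(n-1)}$, where $K_*$ is the larger of the inner and outer dilatations. In $\R^3$ Theorem \ref{T1} gives this with $K_*^{2/3}$ in place of $K_*^{1/2}$.

\section{Prerequisites}
A Sobolev mapping has \emph{finite distortion} if at almost every point either $J_f>0$ or $Df=0$. In the latter case we set $H_f=1$. It is \emph{quasiregular} if moreover $f\in W^{1,3}_{\rm loc}$ and $H_f$ is bounded, and \emph{quasiconformal} if it is also a homeomorphism. We write $|A|$ for the Hilbert--Schmidt norm. A continuous $W:\R^{3\times3}\to\R$ is \emph{quasiconvex} if
\[
\int_{\mathbb T^3}W(A+D\varphi)\ge W(A)
\]
for all $A$ and all smooth $\varphi$ on $\mathbb T^3=\R^3/\mathbb Z^3$. This property is preserved by locally uniform limits. If $|W(A)|\le C|A|^p$, it implies by density that $\int_\Omega W(A+D\varphi)\ge|\Omega|W(A)$ for $\varphi\in W^{1,p}_0(\Omega)$.

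We use three classical facts.
\begin{itemize}
\item A quasiregular mapping lies in $W^{1,p}_{\rm loc}$ for some $p>3$, see \cite{G1,ME}.
\item Gehring's lemma \cite{G1,GM}: let $1\le q<p$ and $0\le g\in L^p_{\rm loc}(\Omega)$. If the $L^p$ mean of $g$ over $B$ is at most a constant times its $L^q$ mean over $2B$, for all balls with $2B\Subset\Omega$, then $g\in L^{p+\varepsilon}_{\rm loc}$ for some $\varepsilon>0$.
\item If a quasiconformal mapping is in $W^{1,p}_{\rm loc}$ with $p>3$, then
\begin{equation}\label{GV}
\frac1{\dim f(E)}-\frac13\ge\Big(1-\frac3p\Big)\Big(\frac1{\dim E}-\frac13\Big),
\end{equation}
see \cite{GV,G1} or \cite[Section 3]{T}.
\end{itemize}

We write $A$ for the value of $Df$ and $h=(h^l_{ij})$ for the value of $D^2f=(\partial_i\partial_jf^l)$. The symbol $D$ applied to a function of $A$ is its derivative in $A$, while $\nabla$, $\partial_k$ and $\dv$ are taken in space after substituting $A=Df$. For smooth $W$ the expression $\E(A,h)=\dv DW(Df)$ is linear in $h$.

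A \emph{flux} is a vector $V(A,h)\in\R^3$, smooth in $A$ and linear in $h$, such that $\dv V(Df,D^2f)$ contains no third derivatives of $f$. This divergence is then a quadratic form $Q(A,h)$ in $h$. A flux multiplied by a smooth function of $A$ is again a flux. We say that $V$ \emph{tames} $W$ at $A$ if
\[
h\neq0\ \text{ and }\ \E(A,h)=0\quad\Longrightarrow\quad Q(A,h)>0.
\]
The pair $(W,V)$ is \emph{tame} if this holds for every $A$. The basic example is $W=|A|^2$ with
\[
V_*=\tfrac14\nabla|Df|^2-\tfrac12Df^T\Delta f,\qquad \dv V_*=\tfrac12\big(|h|^2-|\Delta f|^2\big).
\]

\section{A criterion for quasiconvexity}
The continuation argument in the next proof uses the notion of stable solvability from \cite{FMV}.

\begin{lemma}\label{crit}
Let $(W_t,V_t)$, $0\le t\le1$, be tame pairs which, together with their derivatives in $A$, are continuous in $(t,A)$. Assume that outside a fixed ball $W_t=a_t|A|^2+b_t$ and $V_t=a_tV_*$ with $a_t>0$, and that $W_0$ has this form everywhere. Then $W_1$ is quasiconvex.
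\end{lemma}

\begin{proof}
By compactness $|h|^2\le C_1Q_t(A,h)+C_2|\E_t(A,h)|^2$ for all $t,A,h$. Fix a matrix $A$ and write $\E_tv=\E_t(A+Dv,D^2v)$. A divergence integrates to zero on the torus, so
\begin{equation}\label{W22}
\int_{\mathbb T^3}|D^2v|^2\le C_2\int_{\mathbb T^3}|\E_tv|^2
\end{equation}
for smooth $v$. Since $D^2W_t$ is bounded and continuous, this extends to $v\in W^{2,2}$.

Fix a smooth periodic $\varphi$ and a time $L>0$. Let $\|\cdot\|$ be the norm of $L^2=L^2((0,L)\times\mathbb T^3)$ and let $\dot v$ be the time derivative. Let $X$ consist of all $v$ with $\dot v,D^2v\in L^2$ and $v(0)=\varphi$. For $v\in X$ the energy $I=\int_{\mathbb T^3}W_t(A+Dv)$ is absolutely continuous in time and $\dot I=-\int_{\mathbb T^3}\dot v\cdot\E_tv$. Hence
\[
\|\dot v-\E_tv\|^2=\|\dot v\|^2+\|\E_tv\|^2+2I(L)-2I(0).
\]
The functions $W_t$ are uniformly bounded from below, so \eqref{W22} gives
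\begin{equation}\label{apriori}
\|D^2v\|\le C\big(\|\dot v-\E_tv\|+1\big)
\end{equation}
with $C$ independent of $t$ and $L$. Weak convergence in $X$ implies strong convergence of $Dv$ in $L^2$. Thus $\E_t:X\to L^2$ is weakly continuous, by which we always mean sequentially.

Call $t$ \emph{good} if $\dot v-\E_tv=G(v)$ has a solution $v\in X$ for every weakly continuous $G:X\to L^2$ with bounded range. For $t=0$ the left side is a heat operator, and the Schauder--Tychonoff theorem on a ball of $L^2$ shows that $0$ is good. Choose $\delta>0$ so that $\|\E_{t'}v-\E_tv\|\le\|D^2v\|/(2C)$ when $|t-t'|\le\delta$. We claim that if $t$ is good, then so is every such $t'$.

Given $G$, let $M=2\sup\|G\|+1$. There is a weakly continuous retraction $\Pi$ of $L^2$ onto its closed ball of radius $M$: in an orthonormal basis, truncate the coordinate $g_m$ at the level $(M^2-\sum_{l<m}g_l^2)_+^{1/2}$. As $t$ is good, we can solve
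\[
\dot v-\E_tv=\Pi\big(G(v)+\E_{t'}v-\E_tv\big).
\]
By \eqref{apriori} the argument of $\Pi$ has norm at most $\sup\|G\|+(M+1)/2=M$. So $\Pi$ can be dropped, and $t'$ is good.

It follows that $\dot v=\E_1v$ has a solution in $X$. Its energy is nonincreasing, and by \eqref{apriori} there is a time at which $\int_{\mathbb T^3}|D^2v|^2\le C^2/L$. At that time Taylor's formula and the Poincar\'e inequality give
\[
\int_{\mathbb T^3}W_1(A+D\varphi)\ge\int_{\mathbb T^3}W_1(A+Dv)\ge W_1(A)-C'/L .
\]
Let $L\to\infty$.
\end{proof}

\section{The flux}
The polar decomposition is singular at degenerate matrices, so we apply it to $F=(f,\eta\,\mathrm{id}):\R^3\to\R^6$, where $\eta>0$. Write
\[
DF=RU,\qquad U=(A^TA+\eta^2I)^{1/2},\qquad R^TR=I .
\]
Let $\mu_1,\mu_2,\mu_3$ be the eigenvalues of $U$ and $\sigma_1,\sigma_2,\sigma_3$ their elementary symmetric functions. Both $R$ and the $\sigma_l$ are smooth in $A$. Denote the columns of $R$ by $R_l$ and define
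\[
V=-R^T\dv R .
\]
Expanding $\sum_{i,j}\partial_i\partial_j\langle R_i,R_j\rangle=0$ gives
\begin{equation}\label{divV}
\dv V=\sum_{i<j}\big(\langle\partial_iR_j,\partial_jR_i\rangle-\langle\partial_iR_i,\partial_jR_j\rangle\big),
\end{equation}
so $V$ is a flux.

We compute at a single point. Everything is invariant under rotations of the source and the target, so assume that $A$ is diagonal, with entries of any sign. Put
\[
s_l=A_{ll}/\mu_l,\qquad c_l=\eta/\mu_l,\qquad u_l=\sigma_1-\mu_l,\qquad u=u_1u_2u_3 .
\]
Then $s_l^2+c_l^2=1$, and the vectors $R_l=(s_le_l,c_le_l)$, $N_l=(c_le_l,-s_le_l)$ form an orthonormal basis of $\R^6$. Differentiating $DF=RU$ we find
\begin{equation}\label{dR}
\langle N_l,\partial_iR_j\rangle=\frac{c_lh^l_{ij}}{\mu_j},\qquad
\langle R_l,\partial_iR_j\rangle=\frac{s_lh^l_{ij}-s_jh^j_{il}}{\mu_l+\mu_j},\qquad
\partial_iU_{ll}=s_lh^l_{il}.
\end{equation}
For $n\in\R^3$ we write $[n]=n_1n_2+n_2n_3+n_3n_1$ and note the identity
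\begin{equation}\label{alg}
\Big(\sum u_ln_l\Big)\Big(\sum u_l\mu_ln_l\Big)=u\,[n]+\sum u_l^2\mu_ln_l^2 .
\end{equation}

The eighteen components of $h$ fall into four blocks. Block $0$ consists of $h^1_{23},h^2_{13},h^3_{12}$. For $k=1,2,3$, block $k$ consists of the five numbers $h^k_{ll}$, $h^l_{lk}$. When working with block $k$ we call the other two indices $i,j$ and abbreviate
\[
x=\mu_i\ge y=\mu_j,\qquad z=\mu_k,\qquad s=s_k,\qquad c=c_k .
\]
We use the following linear functions of block $k$:
\begin{gather*}
n_l=\frac{c\,h^k_{ll}}{\mu_l},\qquad \zeta_l=\frac{c\,h^l_{lk}}{\mu_l},\qquad \nu_l=\langle R_l,\partial_lR_k\rangle,\\
S=\nu_i+\nu_j,\qquad m=\frac{y\nu_i+x\nu_j}{x+y},\qquad X_1=\sum_l u_ln_l,\qquad X_2=\sum_l u_l\mu_ln_l .
\end{gather*}
By \eqref{dR} they satisfy
\begin{equation}\label{rel}
\zeta_k=n_k,\qquad s_l\zeta_l=(c+c_l)\nu_l+sn_l\quad(l=i,j).
\end{equation}
Moreover $V_k=S$, and \eqref{divV} becomes $\dv V=q_0+q_1+q_2+q_3$, where
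\[
q_k=-\nu_i\nu_j-[n]+\frac zx\zeta_i^2+\frac zy\zeta_j^2,\qquad
q_0=\sum_k\frac{c_k^2(h^k_{ij})^2}{\mu_i\mu_j}-[\omega].
\]
Here $\omega_1=\langle R_2,\partial_1R_3\rangle$, and $\omega_2,\omega_3$ are obtained by cyclic permutation. From \eqref{dR} we get $\sum u_l\omega_l=0$, so $[\omega]\le0$ by \eqref{alg}. Hence $q_0$ is positive definite on block $0$.

We also need the formulas
\begin{gather}
(\dv D\sigma_2)_k=-su_km+cX_1,\qquad (\dv D\sigma_3)_k=c\,\sigma_3\sum_l\frac{n_l}{\mu_l},\label{EL0}\\
D\sigma_2=\operatorname{diag}(s_lu_l),\qquad c\,\partial_k\sigma_2=\sum_lu_l\mu_ls_l\zeta_l=sX_2+c\,u_iu_jS.\label{dsigma}
\end{gather}
The second line follows from \eqref{dR} and \eqref{rel}. For the first, the derivative of $\sigma_2=\frac12(\sigma_1^2-|DF|^2)$ with respect to $DF$ is $\sigma_1R-DF$. By \eqref{dR} its divergence has the component $\sum_{l\ne k}(\mu_l+z)\nu_l-\sigma_1S=-u_km$ along $R_k$ and the component $X_1$ along $N_k$. The corresponding divergence for the volume element $\sigma_3$ is the normal part of $\sigma_3\sum_l\mu_l^{-2}\partial_l^2F$. Taking the $k$th coordinate in $\R^6$ gives \eqref{EL0}.

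\begin{lemma}\label{sos}
For arbitrary real numbers $\Theta$ and $\Gamma$ put
\begin{gather*}
B_1=u_k(\Theta-m),\qquad B_2=u_iu_jS-\Gamma,\\
\epsilon_1=sB_1+cX_1,\quad \epsilon_2=cB_2+sX_2,\quad Y_1=\frac{sB_2-cX_2}u,\quad Y_2=\frac{cB_1-sX_1}u .
\end{gather*}
Then
\begin{equation}\label{key}
\Theta S+q_k=P_k+\frac{\Gamma(\Theta-m)}{u_iu_j}+\epsilon_1Y_1+\epsilon_2Y_2,
\end{equation}
where
\[
P_k=\frac{y\nu_i^2+x\nu_j^2}{x+y}+\frac1u\sum_lu_l^2\mu_ln_l^2+\frac zx\zeta_i^2+\frac zy\zeta_j^2 .
\]
The form $P_k$ is positive definite on block $k$, and $P_k\ge m^2$.
\end{lemma}

\begin{proof}
The first term of $P_k$ equals $mS-\nu_i\nu_j$ and is at least $m^2$. Combine this with \eqref{alg} and with
\[
(\Theta-m)S=\frac{B_1B_2}u+\frac{\Gamma(\Theta-m)}{u_iu_j},\qquad \frac{B_1B_2-X_1X_2}u=\epsilon_1Y_1+\epsilon_2Y_2 .\qedhere
\]
\end{proof}

By \eqref{EL0} and \eqref{dsigma},
\begin{equation}\label{eps}
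\epsilon_1=su_k\Theta+(\dv D\sigma_2)_k,\qquad \epsilon_2=c(\partial_k\sigma_2-\Gamma).
\end{equation}
This gives our first tame pairs.

\begin{lemma}\label{pure}
The flux $\Psi'(\sigma_2)V$ tames $\Psi(\sigma_2)$ wherever $2\sigma_2\Psi''\ge\Psi'>0$.
\end{lemma}

\begin{proof}
Take $\Gamma=\partial_k\sigma_2$ and $\Theta=\Gamma\Psi''/\Psi'$. Then $\epsilon_2=0$, and $\E_k=0$ means $\epsilon_1=0$. Since $u_iu_j=\sigma_2+z^2$, the right side of \eqref{key} is at least $P_k-m^2\Psi'/(4\sigma_2\Psi'')\ge P_k/2$.
\end{proof}

\section{Quasiconvexity}
Fix $p>3$ and $\beta\in(0,2)$, and put $r=p-2>1$. Let $\chi:(0,\infty)\to[0,\beta]$ be smooth and compactly supported, with
\[
|t\chi'(t)|+|t^2\chi''(t)|\le\delta ,
\]
where $\delta>0$ is small. In this section $\J$ and $\tau$ denote regularized versions of the quantities in the introduction. Set
\[
\J=\frac{(r-1)^2\sigma_3+(2r-1)\det A}{r^2},\qquad
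\Phi(A,t)=t^r\sigma_2-\frac r{r-1}\chi(t)t^{r-1}\J-\frac rp\,t^p .
\]
Then $\partial_t\Phi=rt^{r-2}G(t)$, where
\[
G(t)=t\sigma_2-t^3-\tilde\chi(t)\J,\qquad \tilde\chi=\chi+\frac{t\chi'}{r-1}.
\]
With $t_0=(\sigma_2/3)^{1/2}$ we have $|\J|\le\sigma_3\le t_0^3$, and for small $\delta$ we have $|\tilde\chi|\le1+\beta/2<2$. Hence $G>0$ on $[t_0,(1+\varepsilon)t_0]$ for some $\varepsilon=\varepsilon(\beta)>0$, and $G<0$ on $[2t_0,\infty)$. If $\delta$ is small, then also $G'<0$ beyond $(1+\varepsilon)t_0$. So $G$ has a unique zero $\tau\in(t_0,2t_0)$, which is smooth in $A$. As $G(\sqrt{xy})\ge2xyz-\tilde\chi\J>0$, we see that
\begin{equation}\label{prod}
\mu_i\mu_j\le\tau^2\qquad(i\ne j).
\end{equation}
Define $W(A)=\Phi(A,\tau)$. The next lemma is the heart of the paper.

\begin{lemma}\label{main}
If $\delta=\delta(p,\beta)$ is small enough, then $\tau^rV$ tames $W$ at every $A$ with $\eta\le\delta\tau(A)$.
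\end{lemma}

\begin{proof}
After rescaling $A$, $\eta$ and the argument of $\chi$, we may assume that $\tau=1$ at the point considered. Then $3/4\le\sigma_2\le3$. With $\{l,l',l''\}=\{1,2,3\}$ put
\begin{gather*}
b=\tilde\chi(1),\qquad \alpha=\frac{r-1}r\chi(1),\qquad d_l=b\,\frac{(r-1)^2s_l+(2r-1)s_{l'}s_{l''}}{r^2},\\
g=3-\sigma_2+\tilde\chi'(1)\J,\qquad T=\partial_k\tau .
\end{gather*}
Thus $\sigma_2=1+b\J$ and $b\,D\J=\operatorname{diag}(d_l\sigma_3/\mu_l)$. We use Lemma \ref{sos} with $\Theta=rT$ and $\Gamma=gT$. Differentiating $G(\tau)=0$ gives $\partial_k\sigma_2-b\,\partial_k\J=gT$, where $g=-G'(1)>0$. So $T$ depends only on block $k$, and
\begin{equation}\label{tau}
\epsilon_2=\sigma_3\sum_ld_l\zeta_l,\qquad \sum_l(u_l\mu_ls_l-\sigma_3d_l)\zeta_l=c\,gT .
\end{equation}
Next, $DW=(\partial_A\Phi)(A,\tau)$ and $\dv D\det=0$. By \eqref{EL0} and \eqref{eps} the equation $\E_k=0$ therefore reads
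\begin{equation}\label{EL}
\epsilon_1=su_k(rT-m)+cX_1=r\,xy\,d_kT+\alpha c\,(yz\,n_i+xz\,n_j+xy\,n_k).
\end{equation}
Since $q_0$ is positive definite, it is enough to show that $Q_k=rTS+q_k$ is positive for every nonzero block $k$ that satisfies \eqref{EL}.

Suppose that this fails along a sequence with $\delta\to0$, and hence $\eta\to0$. Passing to subsequences we may assume that every bounded quantity converges, and we denote its limit by the same letter. In the limit $0\le b\le\beta$ and
\begin{equation}\label{CS}
rd_k=(r-1)\alpha s+\gamma,\qquad \alpha^2+\frac{\gamma^2}{2r-1}\le\beta^2<4,
\end{equation}
where $\gamma=b(2r-1)s_is_j/r$. There are four cases. In the last three $\sigma_3\to0$, so that $\sigma_2\to1$ and $g\to2$.

\medskip
\noindent\emph{Case 1: $x,y,z$ have positive finite limits.}
Normalize $(T,\nu,n,\zeta)$ to be a unit vector and pass to the limit. Then $c_l=0$ and $s_l=\pm1$. The number $d=s_ld_l$ is independent of $l$, and satisfies $|d|<2$ and $\sigma_2=1+d\sigma_3$. Equation \eqref{EL} becomes $r(x+y-dxy)T=y\nu_i+x\nu_j$. Hence
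\[
rTS-\nu_i\nu_j=\frac{y\nu_i^2+x\nu_j^2+d\,xy\,\nu_i\nu_j}{x+y-d\,xy},
\]
which is positive definite in $(\nu_i,\nu_j)$ because $xy\le1$.

By \eqref{rel} we have $\zeta_l=ss_ln_l$. So \eqref{tau} becomes $\sum_l(w_{l'}+w_{l''})n_l=0$ with $w_l=1/\mu_l-d/2$, and this gives
\begin{equation}\label{nform}
-(w_i+w_j)[n]=w_jn_i^2+w_in_j^2+w_k(n_i+n_j)^2 .
\end{equation}
The form on the right has determinant $[w]$. Put $a_l=1/\mu_l-1$. The relation $\sigma_2=1+d\sigma_3$ says that $[a]+a_1a_2a_3=2-d>0$. By \eqref{prod} we have $a_l+a_{l'}\ge0$, so at most one $a_l$ is negative, and therefore $[a]\ge0$. Since $w_l=a_l+1-d/2$, we get $w_l+w_{l'}>0$ and $[w]>0$. Thus \eqref{nform} is positive definite. Now $Q_k\le0$ forces $(T,\nu,n,\zeta)=0$, a contradiction.

\medskip
\noindent\emph{Case 2: $x,y$ have positive finite limits and $z\to0$.}
Here $xy\to1$ and $|s_i|,|s_j|\to1$. Put $\xi=cn_k$ and $\xi'=\sqrt z\,n_k$, and normalize $(T,\nu_i,\nu_j,n_i,n_j,\xi,\xi')$ to be a unit vector. Then $\zeta_i,\zeta_j$ are bounded by \eqref{rel}. The number $Z=sB_2-cX_2$ satisfies $sZ=B_2-c\epsilon_2$ and $cZ=s\epsilon_2-X_2$, where
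\[
\epsilon_2=xy\,d_k\,zn_k+O(z),\qquad X_2=xy(n_i+n_j)+u_k\,zn_k+O(z).
\]
So in the limit $S=2T+sZ$ and $n_i+n_j=-cZ$. Multiplying the formula for $cZ$ by $n_k$, we also see that $-n_k(n_i+n_j)\to\xi Z+(u_k-sd_k)\xi'^2$. Therefore
\begin{equation}\label{case2}
rTS-\nu_i\nu_j-n_in_j+\xi Z+(u_k-sd_k)\xi'^2\le0 .
\end{equation}
With $\nu_-=\nu_j-\nu_i$ and $n_-=n_j-n_i$, the limit of \eqref{EL} is
\[
(u_k-\alpha)\xi=\frac{u_k}2Z-(r-1)(u_k-\alpha)sT+\frac{x-y}2(s\nu_--cn_-)+\gamma T .
\]
Note that $u_k=x+y\ge2$, and write $Z=(u_k-\alpha)Z'$. After substituting for $\xi$, the left side of \eqref{case2} becomes
\begin{multline*}
\tfrac14\big(s\nu_--cn_-+(x-y)Z'\big)^2+\tfrac14(c\nu_-+sn_-)^2+(u_k-sd_k)\xi'^2\\
+\big(1-\tfrac14\alpha^2\big)Z'^2+\gamma TZ'+(2r-1)T^2 .
\end{multline*}
The last line is positive definite by \eqref{CS}. Hence all the variables vanish, again a contradiction.

\medskip
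In the two remaining cases we use \eqref{key}. Since $u_iu_j\ge\sigma_2$, $P_k\ge m^2$ and $r>1$, the form
\[
P=P_k+\frac{gT(rT-m)}{u_iu_j}
\]
is comparable to $P_k+T^2/(u_iu_j)$. We normalize $P=1$. It then suffices to show that $\limsup|\epsilon_1Y_1+\epsilon_2Y_2|<1$.

\medskip
\noindent\emph{Case 3: $xy\to0$.}
Now $y\to0$ and $xz\simeq1$, so $c\le y/z=O(xy)$ and $|s|\to1$. Put $M=x+z\gtrsim1$. Then $u_k\simeq x$, $u_i\simeq z$, $u_j=M\simeq u$ and $yM=O(1)$. From $P_k=O(1)$ we read off
\[
m,\nu_j,\zeta_j=O(1),\quad \nu_i=O\big(\sqrt{x/y}\big),\quad \zeta_i=O(x),\quad zn_i,\ xn_k,\ X_2=O(M).
\]
By \eqref{rel} also $n_j=O(1)$, and so $X_1=O(M)$ and $cX_1=O(x)$. The right side of \eqref{EL} is $O(xy(1+|T|))$. Dividing \eqref{EL} by $x$ shows that $T=O(1)$, and hence $\epsilon_1=O(xy)$. In the second equation of \eqref{tau} the coefficient of $\zeta_k$ tends to $\pm1$ and the others are bounded. Thus $\zeta_k=O(1+x)$ and $\epsilon_2=O(y+xy)$. Finally $Y_1=O((xy)^{-1/2})$ and $Y_2=O(1)$. So $\epsilon_1Y_1+\epsilon_2Y_2\to0$.

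\medskip
\noindent\emph{Case 4: $x\to\infty$ and $xy\to\vartheta>0$.}
Now $xz\to1-\vartheta$ and $\sigma_3=O(z)$, while $u_j/x$, $u_k/x$, $u/x$, $xu_i$ and $|s_i|$ all tend to $1$. From $P=1$ we see that
\[
T,\quad \nu_j,\quad n_j,\quad \hat\nu=\nu_i/x,\quad \hat n=n_i/x,\quad \sqrt{xz}\,n_k,\quad \sqrt{xz}\,\zeta_j
\]
are bounded, and by \eqref{tau} so is $\sqrt{xz}\,\zeta_i$. Hence $\epsilon_2=O(\sqrt{z/x})$ and $Y_2=O((xz)^{-1/2})$, so $\epsilon_2Y_2\to0$.

In the limit $m=\nu_j$, $B_2/x=\hat\nu$ and $X_2/x=\hat n$. Since $\epsilon_2\to0$, this gives $\hat\nu=sY_1$ and $\hat n=-cY_1$. Therefore $P=1$ implies $\Xi Y_1^2+\Xi'\le1$, where
\[
\Xi=\vartheta s^2+c^2,\qquad \Xi'=(\nu_j-T)^2+\vartheta n_j^2+(2r-1)T^2 .
\]
Dividing \eqref{EL} by $x$ shows that $cn_k$ is bounded, with limit $-s(rT-\nu_j)-cn_j$. Inserting this in the right side of \eqref{EL}, we find in the limit
\[
\epsilon_1=\alpha\big(\vartheta s(\nu_j-T)+c(1-2\vartheta)n_j\big)+\vartheta\gamma T .
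\]
From $cz=\eta\le y$ we get $c(1-\vartheta)\le\vartheta$, and so
\[
\Xi-\vartheta^2s^2-\frac{c^2(1-2\vartheta)^2}\vartheta=\frac{1-\vartheta}\vartheta\big(\vartheta^2-c^2(1-4\vartheta+\vartheta^2)\big)\ge0 .
\]
Also $\Xi\ge\vartheta^2$. The Cauchy--Schwarz inequality and \eqref{CS} now give $\epsilon_1^2\le\beta^2\,\Xi\,\Xi'$. Hence $|\epsilon_1Y_1|\le\beta/2<1$, which finishes the proof.
\end{proof}

From now on we assume that $\eta<\delta\min\operatorname{supp}\chi$. Where $\tau\notin\operatorname{supp}\chi$ we have $\tau^2=\sigma_2$ and $W=\frac2p\sigma_2^{p/2}$, so Lemma \ref{pure} applies. Elsewhere Lemma \ref{main} applies. Thus $(W,\tau^rV)$ is tame, and it remains so when $\chi$ is multiplied by a constant in $[0,1]$. To use Lemma \ref{crit} we still have to modify the pair near infinity.

\begin{lemma}\label{Wqc}
The function $W$ is quasiconvex.
\end{lemma}

\begin{proof}
Let $\kappa_0=\eta^{-2}$. For $0<\kappa\le\kappa_0$, form $\sigma_2$ and $V$ with $\kappa^{-1/2}$ in place of $\eta$, and put
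\[
F_\kappa=\sigma_2-3/\kappa,\qquad V^\kappa=V/\kappa .
\]
Both extend smoothly to $\kappa=0$, with $F_0=|A|^2$ and $V^0=V_*$. For $A$ in a bounded set, $0\le\kappa\le\kappa_0$ and $\Theta\in\R^3$ we have, in a frame where $A$ is diagonal,
\begin{multline}\label{unif}
\Theta\cdot V^\kappa+\dv V^\kappa\ge C^{-1}|h|^2+\sum_kw_k\Theta_k\partial_kF_\kappa\\
-C|\nabla F_\kappa|^2-C\,|DF_\kappa\,\Theta+\dv DF_\kappa|^2 ,
\end{multline}
where $w_k=(\kappa u_iu_j)^{-1}\simeq1$. To see this, divide \eqref{key} by $\kappa$ and take $\Gamma=\partial_kF_\kappa$, so that $\epsilon_2=0$. Since $\mu_l\simeq\kappa^{-1/2}$ and $c_l\simeq1$, we have $q_0+\sum P_k\gtrsim\kappa|h|^2$ and $Y_1=-X_2/(cu)=O(\kappa|h|)$. Young's inequality gives \eqref{unif} for $\kappa>0$, and the case $\kappa=0$ follows by continuity.

We also need the estimate
\begin{equation}\label{dkappa}
-\partial_\kappa F_\kappa\le\frac{F_\kappa^2}{2(1+\kappa F_\kappa)} .
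\end{equation}
Indeed, $F_\kappa$ is a sum of three terms $\phi=(w-1)/\kappa$, where $w=\sqrt{aa'}$, $a=1+\kappa\lambda_i^2$ and $a'=1+\kappa\lambda_j^2$. From $1/a+1/a'\le1+1/w^2$ we get $\kappa\partial_\kappa w\ge\frac12(w-1/w)$. Hence $-\partial_\kappa\phi\le\phi^2/(2+2\kappa\phi)$, and summing gives \eqref{dkappa}.

Take $\rho_1$ so large that $t_0>\max\operatorname{supp}\chi$ whenever $F_{\kappa_0}\ge\rho_1-1$. Choose $\rho_2$ and a smooth nonincreasing function $\kappa(\rho)$, equal to $\kappa_0$ for $\rho\le\rho_1+1$ and to $0$ for $\rho\ge\rho_2$, with $-\rho^2\kappa'\le1+\kappa\rho$. This is possible because the condition reads $(\rho\kappa)'\ge-1/\rho$, and $\int^\infty d\rho/\rho=\infty$. For $0\le t\le1$ define $\rho^t(A)\ge0$ by
\[
F_{t\kappa(\rho)}(A)=\rho .
\]
A solution exists by the intermediate value theorem. By \eqref{dkappa}, at every solution the left side has derivative at most $1/2$ in $\rho$. So the solution is unique and smooth, and $D\rho^t=\theta\,DF_\kappa$ at $\kappa=t\kappa(\rho^t)$, with a smooth factor $\theta>0$. Note that $\rho^t=|A|^2$ when $|A|^2\ge\rho_2$.

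Given $\Psi$ with $\Psi'>0$ and $\ell=\Psi''/\Psi'\ge0$, consider the pair
\begin{equation}\label{pair}
\big(\Psi(\rho^t),\ \Psi'(\rho^t)\,\theta\,V^{t\kappa(\rho^t)}\big).
\end{equation}
On $\{|A|^2\le\rho_2\}$ apply \eqref{unif} with $\kappa$ frozen at its value at the point, and with $\Theta=\nabla\log(\Psi'\theta)=\ell\nabla\rho^t+O(|h|)$. Differentiating $\kappa$ contributes $O(|\nabla\rho^t|)$ to $\E/(\Psi'\theta)$ and $O(|h||\nabla\rho^t|)$ to $Q/(\Psi'\theta)$. So $\E=0$ implies
\[
\frac{Q}{\Psi'\theta}\ge C^{-1}|h|^2+(C^{-1}\ell-C)|\nabla\rho^t|^2 ,
\]
with $C$ independent of $t$ and $\Psi$. Thus \eqref{pair} is tame there wherever $\ell\ge\Lambda:=C^2$. If $|A|^2>\rho_2$ or $t=0$, then $\E=0$ means $\Delta f=-\ell A\nabla|A|^2$. This gives $Q/\Psi'=\frac12|h|^2+\frac\ell4|\nabla|A|^2|^2$, so any $\ell\ge0$ will do.

Let $\Psi(\rho)=\frac2p(\rho+3\eta^2)^{p/2}$ for $\rho\le\rho_1$. Continue it smoothly, with $\ell\ge0$, so that
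\[
2(\rho+3\eta^2)\ell\ge1\ \text{ on }[0,\rho_1+1],\qquad \ell\ge\Lambda\ \text{ on }[\rho_1+1,\rho_2],
\]
and $\ell=0$ beyond $\rho_2+1$. On $\{F_{\kappa_0}\ge\rho_1\}$ replace $(W,\tau^rV)$ by \eqref{pair} with $t=1$. The two pairs agree for $\rho_1-1\le F_{\kappa_0}\le\rho_1$. By Lemma \ref{pure} and the above, the result $(\widetilde W,\widetilde V)$ is tame. We deform it through tame pairs in four steps.
\begin{enumerate}
\item Scale $\chi$ down to zero. The pair is now \eqref{pair} with $t=1$ everywhere.
\item Keeping $\Psi(0)$ and $\Psi'(0)$ fixed, increase $\ell$ on $[0,\rho_2+1)$ until $\ell\ge\Lambda$ on $[0,\rho_2]$.
\item Decrease $t$ to zero.
\item Scale $\ell$ down to zero.
\end{enumerate}
This path, run backwards, satisfies the assumptions of Lemma \ref{crit}. Hence $\widetilde W$ is quasiconvex. As $\rho_1$ can be taken arbitrarily large, so is $W$.
\end{proof}

\subsection{Proof of Theorem \ref{T4}}
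Choose $\chi$ equal to $\beta$ on $[1/N,N]$, and let $N\to\infty$ and $\eta\to0$. We have $|W|\le C\sigma_2^{p/2}$ uniformly, so $W=O(N^{-p})$ where $\tau<1/N$. Hence $W$ converges locally uniformly to the function given by the same formulas with $\eta=0$ and $\chi\equiv\beta$. For this function $\tau\sigma_2=\tau^3+\beta\J$, so it equals
\[
\frac2p\,\tau^p-\frac\beta{p-3}\,\tau^{p-3}\J .
\]
The cubic has three real roots for all $\beta\le2$, so its largest root is continuous in $(A,\beta)$. Letting $\beta\to2$ we obtain $\frac2{p(p-3)}\B_p$ as a locally uniform limit of quasiconvex functions. \qed

\section{Dimension compression and expansion}
It remains to relate $\B_p$ to the linear dilatation. From here on $\tau$ is again given by \eqref{cubic}.

\begin{lemma}\label{lin}
Let $A$ have determinant $J>0$ and linear dilatation $H$. Then $J\le\tau^3\le HJ$, and
\begin{equation}\label{point}
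-\B_p(A)\ge\Big(\frac pH-p+3\Big)(HJ)^{p/3}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that the singular values are $H\ge y\ge1$. The cubic in \eqref{cubic} is increasing beyond $t_0=((Hy+H+y)/3)^{1/2}$, and $\tau\ge t_0\ge J^{1/3}$. The number $t=(HJ)^{1/3}=(H^2y)^{1/3}$ satisfies $t^2\ge Hy\ge t_0^2$. The value of the cubic at $t$, divided by $y$, is
\[
H^2+2H-H^{5/3}y^{-2/3}-H^{2/3}(1+H)y^{1/3}.
\]
This is concave in $\log y$. It vanishes at $y=H$, and at $y=1$ it equals $v^2(v-1)^3(v+1)\ge0$, where $v=H^{1/3}$. So it is nonnegative, and $\tau\le t$.

With $k=\tau^3/J\in[1,H]$ we have $-\B_p(A)=(p/k-p+3)(kJ)^{p/3}$. This is decreasing in $k\ge1$, which gives \eqref{point}.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}
By Theorem \ref{T4},
\[
\int_\Omega\B_p(Df)\ge|\Omega|\B_p(I)=-3|\Omega|.
\]
Now use \eqref{point}, which trivially holds also where $Df=0$. \qed

\subsection{Proof of Theorem \ref{T1}}
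Let $p$ lie in a compact subinterval of $(3,3K/(K-1))$. The constants below depend only on this interval and on $K$. By \eqref{point}, $\B_p(A)\le-2\varepsilon|A|^p$ for some $\varepsilon>0$ whenever $A=0$, or $\det A>0$ and $A$ has linear dilatation at most $K$. Since $\B_p$ is $p$-homogeneous and continuous in $(p,A)$, such matrices satisfy
\[
\B_p(A+A')\le-\varepsilon|A|^p+C|A'|^p\qquad\text{for all }A' .
\]
Assume that $f\in W^{1,p}_{\rm loc}$, and take $0\le\psi\in C_c^\infty(\Omega)$ and $a\in\R^3$. Theorem \ref{T4} gives $\int\B_p(D(\psi(f-a)))\ge0$, and therefore
\begin{equation}\label{cacc}
\int\psi^p|Df|^p\le C\int|f-a|^p|\nabla\psi|^p .
\end{equation}
Let $p_0>3$ be the supremum of the exponents $p$ with $f\in W^{1,p}_{\rm loc}(\Omega)$, and suppose that $p_0<3K/(K-1)$. As $f$ is locally bounded, \eqref{cacc} and Fatou's lemma show that $f\in W^{1,p_0}_{\rm loc}$. Then \eqref{cacc} with $p=p_0$ and the Sobolev--Poincar\'e inequality give the hypothesis of Gehring's lemma for $|Df|$, with $q=3p_0/(3+p_0)$. So $f\in W^{1,p}_{\rm loc}$ for some $p>p_0$, a contradiction. \qed

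\subsection{Proof of Theorem \ref{T2}}
By Theorem \ref{T1} we can let $p\to3K/(K-1)$ in \eqref{GV}, which gives the left inequality in \eqref{dim}. The inverse $f^{-1}$ is quasiconformal with linear dilatation at most $K$. Applying the same argument to it gives the right inequality. \qed

\section{Examples}
We finish with the sharpness statements, for which the classical examples suffice, compare \cite{GV,A}.

The radial stretching $f(x)=|x|^{1/K-1}x$ has $H_f=K$ and $(H_fJ_f)^{1/3}=\|Df\|=|x|^{1/K-1}$. So $Df\notin L^{3K/(K-1)}$ near the origin. For smaller $p$ the mean of $|x|^{p/K-p}$ over the unit ball is $3/(p/K-p+3)$, which gives equality in \eqref{weighted}.

For Theorem \ref{T2}, fix $d\in(0,3)$ and a large integer $N$. Place $N^3$ disjoint closed balls of radius $R=1/(4N)$ in the unit ball, and define $\lambda\in(0,1)$ by $N^3(\lambda R)^d=1$. Let the mapping be the identity outside these balls. In each ball $B(a,R)$ let it be
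\[
x\mapsto a+(x-a)\big(|x-a|/R\big)^{1/K-1}\qquad\text{for }\lambda R\le|x-a|\le R,
\]
and the matching similarity on $B(a,\lambda R)$. Repeat the construction inside each inner ball.

The approximating mappings are uniformly quasiconformal and converge to a quasiconformal mapping $f_N$. Off a self-similar Cantor set $E_N$ of dimension $d$, the limit agrees locally with one of them. Hence $H_{f_N}\le K$ almost everywhere. The image $f_N(E_N)$ is self-similar with $N^3$ disjoint pieces and ratio $\lambda^{1/K}R$. Thus
\[
\frac1{\dim f_N(E_N)}=\frac{\log(4N)+K^{-1}\log(1/\lambda)}{3\log N}\longrightarrow\frac13+\frac1K\Big(\frac1d-\frac13\Big)
\]
as $N\to\infty$. Placing translates of these examples in disjoint balls, we obtain a single mapping and a set of dimension $d$ with equality on the left of \eqref{dim}. The inverse mapping gives equality on the right, and the dimension of the image set runs through $(0,3)$ as $d$ does.

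\end{document}
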